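\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Assumption}
\newtheorem{example}{Example}[section]

\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbN}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ind}{\mathbb I}
\newcommand{\F}{\mathsf F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\gep}{\varepsilon}
\newcommand{\ha}{h_c^{\rm ann}}

\begin{document}

\title[The order of the transition for disordered multivariate renewals]{The order of the denaturation transition\\ for multivariate renewals in a random environment}
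\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a $d$-dimensional renewal process pinned by a random field. For $d=2$ this is the generalized Poland--Scheraga model of DNA denaturation. The field is any dissociated exchangeable array. It may be i.i.d., or it may be generated by independent random sequences carried by the strands, in which case it is correlated along entire rows and columns. We prove that the transition is of infinite order if and only if the quenched and annealed critical points differ. For $d=2$ and loop exponent $2+\alpha$, we determine the critical exponent for every $\alpha>0$ and every strength of the disorder: it is $1/\alpha$ if the two critical points coincide, and $+\infty$ otherwise. When $\alpha>1$, the second case holds for every non-constant field. This proves the smoothing conjecture of Berger, Giacomin and Khatib, with the conjectured exponents, which are at most $4/3$, replaced by $+\infty$. The main tool is a surgery that splices rare pieces of environment into all the strands at the contact points of a near-critical polymer.
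\end{abstract}

\maketitle
\tableofcontents

\section{Setting of the paper}

\subsection{Multivariate renewals}
Let $d\ge2$, $\bbN=\{1,2,\ldots\}$ and $\one=(1,\ldots,1)$. For $x=(x^{(1)},\ldots,x^{(d)})$ we write $|x|$ for the $\ell^1$ norm. Inequalities between vectors are coordinatewise, so $x<y$ means that $x^{(j)}<y^{(j)}$ for all $j$. We set $(x,y]=\{z\in\mathbb Z^d: x<z\le y\}$. A \emph{chain} is a finite sequence $z_1<\cdots<z_n$.

Let $\tau=(\tau_n)_{n\geq0}$ be a renewal process with $\tau_0=0$ and $\bP(\tau_1=x)=K(x)$, where $K$ is a probability on $\bbN^d$. One thinks of $d$ strands, and a point $x\in\tau$, called a \emph{contact}, binds together the monomers $x^{(1)},\ldots,x^{(d)}$.

\begin{hyp}\label{hyp:K}
There are $c_0,\kappa>0$ and $a\in(0,1]$ such that $K(x)\ge c_0|x|^{-\kappa}$ for all $x\in\bbN^d$, and $\sum_x|x|^aK(x)<\infty$.
\end{hyp}

The main example is
\begin{equation}\label{eq:regK}
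K(x)=\varphi(|x|)\,|x|^{-(d+\alpha)},\qquad \alpha>0,
\end{equation}
with $\varphi$ positive and slowly varying. For $d=2$ it defines the \emph{generalized Poland--Scheraga} (gPS) model \cite{GO,GK}. Assumption~\ref{hyp:K} also covers the anisotropic examples of \cite[Section~2.2]{Ber}, whose coordinates have different scalings.

\subsection{The disorder}
Write $[d]=\{1,\ldots,d\}$, and let $x_A=(x^{(j)})_{j\in A}$ for $A\subset[d]$. The \emph{environment} is a family $\xi=(\xi^A_z)$ of independent uniform variables on $[0,1]$, indexed by the non-empty sets $A\subset[d]$ and by $z\in\bbN^A$. Its law is $\bbP$, and we call $A$ the \emph{type} of $\xi^A_z$.

\begin{hyp}\label{hyp:omega}
The disorder is $\omega_x=V\big((\xi^A_{x_A})_{A\neq\emptyset}\big)$, $x\in\bbN^d$, for a measurable function $V$. We have $\bbE|\omega_x|<\infty$, and $\beta>0$ is such that $\lambda:=\log\bbE e^{\beta\omega_x}<\infty$.
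\end{hyp}

By the Aldous--Hoover theorem \cite[Ch.~7]{Kal}, arrays of this form are exactly the dissociated, separately exchangeable arrays. We will not use this fact. Two cases are of special interest.

\begin{example}\label{ex:iid}
If $V$ depends only on the variable of type $[d]$, the field $\omega$ is i.i.d. For $d=2$ this is the model of \cite{BGK}.
\end{example}

\begin{example}\label{ex:strand}
If $d=2$ and $\omega_{(i,j)}=V(\xi^{\{1\}}_i,\xi^{\{2\}}_j)$, each strand carries its own random sequence, and a pair of monomers is rewarded according to their two letters. This choice is proposed in \cite[Section~1.3]{BGK} as a step towards a realistic disorder. Product functions $V$ are studied in \cite{Leg,BL}.
\end{example}

A variable $\xi^A_z$ is \emph{attached} to the box $(x,y]$ if $x_A<z\le y_A$. If $y\le x'$, no variable is attached to both $(x,y]$ and $(x',y']$. In particular the values of $\omega$ along a chain are independent. We denote by $T_x$ the shift, $(T_x\xi)^A_z=\xi^A_{z+x_A}$.

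\subsection{First notations}
For $h\in\mathbb R$ and $y\in\bbN^d$, the partition function is
\begin{equation}\label{eq:Z}
Z_y(h)=\sum_{n\ge1}\ \sum_{0=x_0<x_1<\cdots<x_n=y}\ \prod_{i=1}^nK(x_i-x_{i-1})\,e^{\beta\omega_{x_i}+h}.
\end{equation}
The sequences in this sum are the \emph{paths} from $0$ to $y$, the points $x_1,\ldots,x_n$ are their contacts, and the product is their \emph{weight}. Normalizing the weights gives the polymer measure $\bP^{h}_y$. We have $Z_{x+y}\ge Z_x\,(Z_y\circ T_x)$, with independent factors, and $T_\one$ is ergodic. By Kingman's theorem the free energy
\[
\F(h)=\lim_{N\to\infty}\frac1N\log Z_{N\one}(h)
\]
exists a.s.\ and in $L^1$. It is finite, convex and non-decreasing. The path with a single jump shows that $\F\ge0$, and the path with steps $\one$ shows that $\F(h)>0$ for large $h$. Adding one last jump to the paths also shows that the free energies in the other directions of $(0,\infty)^d$ are bounded above and below by multiples of $\F$, so we only consider the diagonal.

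The quenched and annealed critical points are
\[
h_c=\sup\{h:\F(h)=0\},\qquad \ha=-\lambda .
\]
Indeed $\bbE Z_y(h)$ is the partition function without disorder at parameter $h+\lambda$. In particular $\bbE Z_y(\ha)=\bP(y\in\tau)\le1$, so $h_c\ge\ha$. By continuity $\F(h_c)=0$. The object of this paper is the critical exponent
\begin{equation}\label{eq:nu}
\nu=\lim_{\delta\downarrow0}\frac{\log\F(h_c+\delta)}{\log\delta},
\end{equation}
whose existence is part of the question.

\subsection{Overview of the literature and of the results}
Berger \cite{Ber} obtained sharp and uniform estimates on the multivariate renewal function $\bP(y\in\tau)$. One of their stated uses is to control the intersection of two renewals, which governs the effect of a small disorder in the gPS model. Here is what is known about that effect, for $d=2$ and $K$ as in \eqref{eq:regK}.

\smallskip
$\ast$ Without disorder, $\nu=1/\min(\alpha,1)$ \cite{GK}. The transition is of first order when $\alpha>1$.

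$\ast$ For an i.i.d.\ field, Berger, Giacomin and Khatib \cite{BGK} prove that $h_c=\ha$ and $\nu=1/\alpha$ if $\alpha<1$ and $\beta$ is small, and that $h_c>\ha$ for all $\beta>0$ if $\alpha>1$. They explain why the smoothing argument of Giacomin and Toninelli \cite{GT} only gives the trivial bound $\F(h_c+\delta)\le C\delta$ in this model. Their Conjecture~1.5 is that the upper limit in \eqref{eq:nu} is at least $2\alpha/(\alpha+1)$ for $\alpha\in(1,2)$, and at least $4/3$ for $\alpha\ge2$. We are not aware of a proof even that the first order transition is rounded.

$\ast$ For products of two random sequences, Legrand \cite{Leg} gives criteria for the relevance and irrelevance of disorder, in terms of the critical point and of the order of the transition. These criteria depend on the law of the letters. We know of no upper bound on $\F(h_c+\delta)$ better than a fixed power of $\delta$.

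\smallskip
Related models suggest that much more is true. For univariate pinning with relevant disorder, a transition of infinite order is predicted in \cite{TC,DR}, and it is proved for the Derrida--Retaux recursion in \cite{CDDHLS}. Lacoin \cite{Lac} proved that the localization transition of the directed polymer is of infinite order when the transverse dimension is at least three.

We obtain the following. (i) In every dimension and for all the fields above, a shift of the critical point forces $\nu=+\infty$. (ii) Without a shift, the transition has finite order. (iii) For the gPS model, $\nu$ exists for all values of the parameters and is either $1/\alpha$ or $+\infty$.

The statements are in Section~\ref{sec:results}. Section~\ref{sec:rare} contains an estimate used throughout. Section~\ref{sec:I}, which is the core of the paper, treats the case $h_c>\ha$, and Section~\ref{sec:II} treats the case $h_c=\ha$. Section~\ref{sec:shift} shows that the first case holds in dimension two when $\alpha$ is large enough.

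\section{The order of the transition}\label{sec:results}

\subsection{A dichotomy in any dimension}

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{hyp:K} and~\ref{hyp:omega} hold.
\begin{enumerate}
\item[I.] If $h_c>\ha$, then $\nu=+\infty$. That is, for every $k$,
\[
\F(h_c+\delta)=O(\delta^k)\qquad\text{as }\delta\downarrow0 .
\]
\item[II.] If $h_c=\ha$, there is a finite $k$ such that $\F(h_c+\delta)\ge\delta^k$ for all small $\delta>0$.
\end{enumerate}
\end{theorem}

In case I, convexity shows that the contact fraction $\F'(h_c+\delta)$ also vanishes faster than any power of $\delta$, for either one-sided derivative. At the critical point itself there are very few contacts.

\begin{corollary}\label{cor:paths}
If $h_c>\ha$, then for every $\gep>0$
\[
\lim_{N\to\infty}\bbE\,\bP^{h_c}_{N\one}\big(\text{the path has at least $N^\gep$ contacts}\big)=0 .
\]
\end{corollary}

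\subsection{The critical exponent of the generalized Poland--Scheraga model}

\begin{theorem}\label{thm:gps}
Let $d=2$, let $K$ be given by \eqref{eq:regK}, and let $\omega$ satisfy Assumption~\ref{hyp:omega} and not be a.s.\ constant. Then the limit \eqref{eq:nu} exists, and
\[
\nu=\begin{cases}1/\alpha&\text{ if }h_c=\ha,\\ +\infty&\text{ if }h_c>\ha.\end{cases}
\]
The second case holds, whatever the value of $\beta>0$, in each of the following situations:
\begin{enumerate}
\item[(a)] $\alpha>1$;
\item[(b)] $\alpha>1/2$, and $\bbE[e^{\beta\omega_\one}\mid\xi^{\{j\}}_1]$ is not a.s.\ constant for $j=1$ or for $j=2$.
\end{enumerate}
\end{theorem}

\subsubsection*{Comments on the i.i.d.\ case}
Part (a) proves \cite[Conjecture~1.5]{BGK}: an arbitrarily small disorder turns the first order transition into one of infinite order. For $\alpha<1$ both values of $\nu$ can occur. With a Gaussian field, $\nu=1/\alpha$ for small $\beta$ by \cite{BGK}, and $\nu=+\infty$ for large $\beta$ by Lemma~\ref{lem:crit} below with $n=1$.

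\subsubsection*{Comments on correlated fields}
In Example~\ref{ex:strand}, condition (b) holds as soon as $\alpha>1/2$ and some letters bind better than others on average. The shifts of the critical point in (a) and (b) extend results of \cite{BGK,Leg} to general arrays. We include a short proof so that Theorem~\ref{thm:gps} is unconditional.

\subsubsection*{Comments on the scope}
We obtain no rate in case I, and in particular not the behavior $\exp(-c/\sqrt\delta)$ predicted in \cite{TC,DR} for $d=1$. In case II we identify $\nu$ under \eqref{eq:regK} with $\alpha\le1$, in any dimension, but not when $d\ge3$ and $\alpha>1$. Two strands that carry the \emph{same} sequence do not satisfy Assumption~\ref{hyp:omega}. Sections~\ref{sec:rare}--\ref{sec:II} remain valid for $d=1$, but our concern is the multivariate model.

\subsection{About the proof}
Raising $h$ by $\delta$ amounts to marking each contact with probability close to $\delta$. We take a polymer at $h_c+\delta$, cut all the strands at each marked contact, and splice in a rare favorable piece of environment, which we call a \emph{seed}. Seeds are chosen to have an almost optimal ratio of reward to entropic cost at $h_c$. The freedom in the choice of the marked contacts gives an extra reward $\log(1/\delta)$ per seed, provided that the seeds can be located in the new environment. This is the case when their cost is a large multiple of $\log(1/\F(h_c+\delta))$. If $\F(h_c+\delta)$ were a power of $\delta$, the new environment would then beat the optimal ratio.

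With correlated disorder, a seed may be rare because of one strand only, and then it cannot be located on the others. For this reason the cost is not the relative entropy, but the largest of the normalized entropies of the marginals, see \eqref{eq:J}. A maximum of this kind appears in the work of Dembo, Karlin and Zeitouni \cite{DKZ} on sequence matching. Comparing reward and entropy at the critical point is in the spirit of the variational formula of Cheliotis and den Hollander \cite{CdH}. The expansion around the critical point, and the use of an optimal tail exponent there, have counterparts in \cite{Lac}. Section~\ref{sec:rare} is the rare stretch strategy of \cite{GT}. Sections~\ref{sec:II} and~\ref{sec:shift} use fractional moments and changes of measure as in \cite{CV,Ton,DGLT}; see \cite{JL} for a related dichotomy for directed polymers.

\smallskip\noindent\textit{Conventions.} The constants $c,C$ may change from line to line. The indicator of an event is written $\ind$, and $0\log0=0$. We use the bound $\sum_{i\le r}\binom ni\le(en/r)^r$, valid for real $r\in(0,n]$.

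\section{A rare stretch estimate}\label{sec:rare}

The weight of a chain $x_1<\cdots<x_n$ is $\prod_{i=1}^ne^{\beta\omega_{x_i}+h}\prod_{i=2}^nK(x_i-x_{i-1})$. For $L\in\bbN$, let $Y_L(h)$ be the total weight of the non-empty chains in $(0,L\one]$. Since $K\le1$, we have $Z_y\le Y_L$ for $y\le L\one$.

\begin{lemma}\label{lem:rare}
Let $C_0=e(2d)^\kappa/c_0$. For all $h\in\mathbb R$, $L\in\bbN$ and $p\in(0,1]$,
\[
\bbP\big(Y_L(h)\ge C_0(L/p)^\kappa\big)\ge p\quad\Longrightarrow\quad\F(h)\ge p/L .
\]
\end{lemma}

\begin{proof}
Call the cube $((i-1)L\one,iL\one]$ good if the corresponding translate of $Y_L$ is at least $C_0(L/p)^\kappa$. The cubes are good independently. Let $i_1<i_2<\cdots$ be the good indices, and $i_0=0$. The gaps $G_n=i_n-i_{n-1}$ are i.i.d.\ with mean at most $1/p$.

A jump from a point of the $(n-1)$-th good cube (from the origin if $n=1$) to a point of the $n$-th one has positive coordinates and norm at most $2dLG_n$. Put $N_n=i_nL+1$, and keep only the paths that visit each of the first $n$ good cubes and then jump to $N_n\one$. We get
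\[
Z_{N_n\one}\ge c_0(dL)^{-\kappa}e^{\beta\omega_{N_n\one}+h}\prod_{r=1}^n e\,(pG_r)^{-\kappa}.
\]
By Jensen's inequality $\bbE\log(pG_1)\le0$, and $\omega_{N\one}/N\to0$ a.s. Hence $\liminf_n n^{-1}\log Z_{N_n\one}\ge1$ a.s., while $\lim_nN_n/n\le L/p$.
\end{proof}

\begin{corollary}\label{cor:moment}
If $\F(h)=0$, then $\bbE[Z_y(h)^{1/(2\kappa)}]\le1$ for all $y\in\bbN^d$.
\end{corollary}

\begin{proof}
Let $q=1/(2\kappa)$. Lemma~\ref{lem:rare} gives $\bbP(Y_L\ge C_0L^\kappa s)\le s^{-2q}$ for $s\ge1$, so $\bbE Y_L^q\le C\sqrt L$. Therefore $(\bbE Z_y^q)^n\le\bbE Z_{ny}^q\le C\sqrt{n|y|}$ for every $n$.
\end{proof}

\section{Proof for case I: $h_c>\ha$}\label{sec:I}

In this section all weights are evaluated at $h=h_c$, unless another value is displayed.

\subsection{Patterns, rewards and costs}
For $A\subset[d]$, let $\cF_A$ be generated by the variables whose type is contained in $A$; $\cF_\emptyset$ is trivial. For an integrable $f$ we write $f_A=\bbE[f\mid\cF_A]$.

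A \emph{pattern} is a pair $(y,f)$, where $y\in\bbN^d$ and $f$ is a bounded probability density with respect to $\bbP$ that depends only on the variables attached to $(0,y]$. Its reward, marginal entropies and cost are
\begin{equation}\label{eq:J}
\Phi(f)=\bbE\Big[f\log\frac{Z_y}f\Big],\qquad H_A(f)=\bbE[f\log f_A],\qquad J(f)=\max_{A\ne\emptyset}\frac{H_A(f)}{|A|}.
\end{equation}
They are finite, since $\log Z_y$ is integrable, and $H_A\ge0$. Define
\[
R=\sup\big\{\Phi(f)/J(f):\ (y,f)\text{ a pattern with }J(f)>0\big\}.
\]

\begin{lemma}\label{lem:R}
We have $0<R<\infty$, and $\Phi(f)\le RJ(f)$ for every pattern.
\end{lemma}

\begin{proof}
Let $q=1/(2\kappa)$. By Jensen's inequality and Corollary~\ref{cor:moment}, $\bbE[f\log(Z_y^q/f)]\le0$. Hence $\Phi(f)\le2\kappa H_{[d]}(f)\le2\kappa d\,J(f)$. This shows that $R<\infty$, and that $\Phi\le0$ when $J=0$.

Since $h_c+\lambda>0$, for $s<1$ close enough to $1$ we have
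\[
\sum_ys^{|y|}\,\bbE Z_y=\sum_{n\ge1}\big(e^{h_c+\lambda}\,\bE s^{|\tau_1|}\big)^n=\infty .
\]
So $\bbE Z_y>1$ for some $y$, and $\bbE\min(Z_y,C)>1$ for some $C$. The density $f$ proportional to $\min(Z_y,C)$ has $\Phi(f)\ge\log\bbE\min(Z_y,C)>0$. Thus $R>0$.
\end{proof}

\subsection{Seeds}
From now on $\gep\in(0,1/81]$ is fixed.

\begin{lemma}\label{lem:seed}
There are $J_0>0$, $y_0\in\bbN^d$ and numbers $u_A\in[0,|A|]$, with $u_A=|A|$ for at least one non-empty $A$, such that the following holds for all large $n$. Set $t=nJ_0$ and $\ell=ny_0$. There are a pattern $(\ell,g)$ and events $\cE_A\in\cF_A$, depending only on the variables attached to $(0,\ell]$, such that for all $B\subset A\subset[d]$
\begin{enumerate}
\item[(i)] $Z_\ell\ge e^{(R-\gep)t}g$;
\item[(ii)] $\{g>0\}\subset\cE_A$ and $g_A\le e^{(u_A+\gep)t}\,\ind_{\cE_A}$;
\item[(iii)] $\bbP(\cE_A\mid\cF_B)\le e^{-(u_A-u_B-\gep)t}$.
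\end{enumerate}
\end{lemma}

\begin{proof}
Choose a pattern $(y_0,f)$ with $J_0:=J(f)>0$ and $\Phi(f)\ge(R-\gep/3)J_0$, and set $u_A=H_A(f)/J_0$. Let $\bar f=\prod_{i=0}^{n-1}f\circ T_{iy_0}$. The factors depend on disjoint sets of variables. So $\bar f$ is a density, and $\bar f_A=\prod_{i=0}^{n-1}f_A\circ T_{iy_0}$. Define
\begin{gather*}
\cE_A=\big\{|\log\bar f_B-u_Bt|\le\gep t/3\ \text{ for all }B\subset A\big\},\\
\cE=\cE_{[d]}\cap\Big\{\sum_{i=0}^{n-1}\log(Z_{y_0}/f)\circ T_{iy_0}\ge n\Phi(f)-\gep t/3\Big\}.
\end{gather*}
By the law of large numbers under $\bar f\,d\bbP$, we have $\bbE[\bar f\,\ind_\cE]\ge1/2$ for large $n$. We also take $n$ so large that $e^{\gep t/3}\ge2$, and we let $g=\bar f\,\ind_\cE/\bbE[\bar f\,\ind_\cE]$.

Then (i) follows from $Z_\ell\ge\prod_iZ_{y_0}\circ T_{iy_0}$. Since $\cE\subset\cE_A\in\cF_A$, we have $g_A\le2\bar f_A\ind_{\cE_A}$, which gives (ii). Finally,
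\[
\ind_{\cE_A}\le e^{-(u_A-\gep/3)t}\,\bar f_A\ \ind\big\{\bar f_B\le e^{(u_B+\gep/3)t}\big\},
\]
and conditioning on $\cF_B$ gives (iii).
\end{proof}

We call a non-empty set $A$ \emph{tight} if $u_A\ge|A|-1/2$. At least one set is tight. Since $u_{A\setminus\{j\}}\le|A|-1$, item (iii) gives
\begin{equation}\label{eq:tight}
\bbP\big(\cE_A\mid\cF_{A\setminus\{j\}}\big)\le e^{-t/3}\qquad\text{if $A$ is tight and $j\in A$.}
\end{equation}
This is the reason for the choice of $J$: a marginal that matters for the cost stays rare when all the strands but one are prescribed.

\subsection{Marked contacts}
Let $\delta>0$ be small, and set
\begin{equation}\label{eq:w}
\rho=e^\delta-1\le1,\qquad\F_\delta=\F(h_c+\delta)>0,\qquad w=d\log\big(36e/\F_\delta^2\big).
\end{equation}
Note that $w\to\infty$ as $\delta\downarrow0$. We apply Lemma~\ref{lem:seed} with $n=\lceil w/(J_0\sqrt\gep)\rceil$, so that
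\begin{equation}\label{eq:t}
9w\le w/\sqrt\gep\le t\le w/\sqrt\gep+J_0,\qquad|\ell|\le C_\gep w .
\end{equation}
These quantities stay fixed while $N\to\infty$.

For a chain $I$ in $(0,N\one]$, let $Z(I)$ be the total weight of the paths from $0$ to $N\one$ that contain $I$. Writing $e^\delta=1+\rho$ at each contact, we get
\[
Z_{N\one}(h_c+\delta)=\sum_{m=0}^NZ^{(m)},\qquad Z^{(m)}:=\rho^m\sum_{|I|=m}Z(I)\le\binom NmZ_{N\one}(h_c),
\]
because a path has at most $N$ contacts.

\begin{lemma}\label{lem:m}
For all large $N$ there is a deterministic integer $m$ such that $N\F_\delta^2/36\le m\le N$ and $\bbP(Z^{(m)}\ge1)\ge1/(2N)$.
\end{lemma}

\begin{proof}
With probability at least $1/2$, both $Z_{N\one}(h_c+\delta)\ge(N+1)e^{N\F_\delta/2}$ and $Z_{N\one}(h_c)\le e^{N\F_\delta/6}$ hold. On this event some $m$ satisfies $Z^{(m)}\ge e^{N\F_\delta/2}$, and then $\binom Nm\ge e^{N\F_\delta/3}$. In particular $m\ge1$. Since $s\log(e/s)\le2\sqrt s$ on $(0,1]$, we obtain $2\sqrt{m/N}\ge\F_\delta/3$. There are at most $N$ possible values of $m$, and we take the most likely one.
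\end{proof}

Fix this $m$. From now on $I$ denotes a chain of $m$ points in $(0,N\one]$. The number of such chains is
\begin{equation}\label{eq:count}
\binom Nm^d\le(eN/m)^{dm}\le e^{mw}.
\end{equation}
Define
\[
p_I=\frac{\ind\{Z^{(m)}\ge1\}}{\bbP(Z^{(m)}\ge1)}\cdot\frac{\rho^mZ(I)}{Z^{(m)}} .
\]
It is a function of the variables attached to $(0,N\one]$, and
\begin{equation}\label{eq:pI}
\sum_I\bbE p_I=1,\qquad\sum_Ip_I\le2N,\qquad Z(I)\ge\frac{\rho^{-m}}{2N}\,p_I .
\end{equation}

\subsection{Insertion of the seeds}
Let $M=N\one+m\ell$. For $I=(z_1<\cdots<z_m)$, put $s_i=z_i+(i-1)\ell$. On the strand $j$, the $m$ \emph{inserted intervals} $(s_i^{(j)},s_i^{(j)}+\ell^{(j)}]$ are disjoint subsets of $(0,M^{(j)}]$. Removing them leaves $N$ integers, which we relabel $1,\ldots,N$ in increasing order.

Among the variables attached to $(0,M]$, remove all those that have at least one index in an inserted interval, and relabel the others. This gives an environment $\xi^I$ on $(0,N\one]$. Under $\bbP$ it consists of independent uniform variables, and it is independent of the variables attached to the boxes $(s_i,s_i+\ell]$. Set
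\[
D_I=p_I(\xi^I)\prod_{i=1}^mg\circ T_{s_i},\qquad D=\sum_ID_I .
\]
By \eqref{eq:pI}, $(M,D)$ is a pattern.

We need to know in how many ways the seeds can be located. For non-empty $A$, an \emph{$A$-chain} is a chain $I'=(z'_1<\cdots<z'_m)$ in $\{1,\ldots,N\}^A$, and we put $s'_i=z'_i+(i-1)\ell_A$. As $\cE_A\in\cF_A$, a translate of $\cE_A$ only depends on the coordinates of the translation that lie in $A$. Call $I'$ \emph{admissible} if the $m$ translates of $\cE_A$ by $s'_1,\ldots,s'_m$ all occur. Let $\cN_A$ be the number of admissible $A$-chains. By \eqref{eq:count}, $\cN_A\le e^{mw}$. If $D_I>0$, the projection $I_A$ of $I$ is admissible, so $\cN_A\ge1$ on $\{D>0\}$.

\begin{proposition}\label{prop:insert}
For every non-empty $A\subset[d]$,
\begin{align}
\Phi(D)&\ge m\log(1/\rho)+m(R-\gep)t-\log(2N)-\bbE[D\log\cN_A],\label{eq:Phi}\\
H_A(D)&\le m(u_A+\gep)t+\log(2N)+\bbE[D\log\cN_A].\label{eq:H}
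\end{align}
\end{proposition}

\begin{proof}
Let $Z_I$ be the total weight of the paths from $0$ to $M$ that contain $s_i$ and $s_i+\ell$ for every $i$. Put $z_0=0$, $z_{m+1}=N\one$. The portions of such a path outside the seeds lie in the boxes $(z_i,z_{i+1}]+i\ell$, $0\le i\le m$, and there $\xi$ is the translate of $\xi^I$ on $(z_i,z_{i+1}]$. Hence
\[
Z_I=Z(I)(\xi^I)\prod_{i=1}^mZ_\ell\circ T_{s_i}\ \ge\ \frac{\rho^{-m}}{2N}\,e^{m(R-\gep)t}\,D_I,
\]
by \eqref{eq:pI} and Lemma~\ref{lem:seed}(i). A contact of a given path is determined by any one of its coordinates. So a given path contributes to $Z_I$ for at most one $I$ with a given projection $I_A$. It follows that
\[
\cN_A\,Z_M\ge\sum_{I:\,D_I>0}Z_I\ge\frac{\rho^{-m}}{2N}\,e^{m(R-\gep)t}\,D,
\]
which gives \eqref{eq:Phi}.

The factors of $D_I$ depend on disjoint sets of variables, and relabeling preserves types. Therefore
\[
\bbE[D_I\mid\cF_A]=(p_I)_A(\xi^I)\prod_{i=1}^mg_A\circ T_{s_i}.
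\]
The variables of $\xi^I$ whose type is contained in $A$ depend on $I$ only through $I_A$. By \eqref{eq:pI}, the sum of $(p_I)_A(\xi^I)$ over the chains $I$ with a given projection is thus at most $2N$. Lemma~\ref{lem:seed}(ii) now gives $\bbE[D\mid\cF_A]\le2Ne^{m(u_A+\gep)t}\cN_A$, and \eqref{eq:H} follows.
\end{proof}

\subsection{Locating the seeds}

\begin{proposition}\label{prop:locate}
Let $\Delta=9w^2/t+2d\log(2e|\ell|)+1$. If $A$ is tight and $N$ is large enough, then
\[
\log(2N)+\bbE[D\log\cN_A]\le m\Delta .
\]
\end{proposition}

\begin{proof}
Fix a chain $I$, and let $\mathbb Q_I$ be the probability with density $\prod_ig\circ T_{s_i}$. Then $D_I\,d\bbP\le2N\,d\mathbb Q_I$. Given an $A$-chain $I'$, say that the index $i$ is \emph{free} if for some $j=j(i)\in A$ the interval $(s_i'^{(j)},s_i'^{(j)}+\ell^{(j)}]$ meets none of the intervals inserted by $I$ on the strand $j$. Let $r(I,I')$ be the number of free indices.

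\smallskip
\emph{Step 1: free indices are unlikely.} We claim that
\begin{equation}\label{eq:free}
\mathbb Q_I(I'\text{ is admissible})\le e^{-t\,r(I,I')/3}.
\end{equation}
For a free index $i$, let $\mathcal V_i$ be the set of variables $\xi^B_z$ with $j(i)\in B\subset A$ and $(s'_i)_B<z\le(s'_i)_B+\ell_B$. None of them is attached to a box $(s_k,s_k+\ell]$. So under $\mathbb Q_I$ they are independent, uniform, and independent of all other variables. The intervals of distinct points of $I'$ are disjoint on each strand of $A$. Hence the sets $\mathcal V_i$ are disjoint, and $\mathcal V_i$ enters only the $i$-th translate of $\cE_A$. The other variables that enter this translate have types contained in $A\setminus\{j(i)\}$.

Condition on all variables outside $\bigcup_i\mathcal V_i$. The translates of $\cE_A$ at the free indices become independent, and each has probability at most $e^{-t/3}$ by \eqref{eq:tight} and $\mathbb Q_I\ll\bbP$. This proves \eqref{eq:free}.

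Let $r_0=9mw/t$, which is at most $m$ by \eqref{eq:t}. Let $\mathcal B_I$ be the event that some admissible $I'$ has $r(I,I')\ge r_0$. By \eqref{eq:count} and \eqref{eq:free},
\begin{equation}\label{eq:bad}
\sum_I\bbE[D_I\ind_{\mathcal B_I}]\le2N\,e^{2mw}\,e^{-tr_0/3}=2Ne^{-mw}.
\end{equation}

\smallskip
\emph{Step 2: few chains have few free indices.} An $A$-chain is determined by the sets $\{s_i'^{(j)}:i\le m\}$, $j\in A$, which are subsets of $\{1,\ldots,2N\ell^{(j)}\}$. Let $U_j$ be the set of integers at distance less than $\ell^{(j)}$ from one of the $s_i^{(j)}$, so $|U_j|\le2m\ell^{(j)}$. If $r(I,I')<r_0$, the $j$-th set has at most $m$ points in $U_j$ and at most $r_0$ points outside. The logarithm of the number of choices for this set is at most
\[
m\log(2e\ell^{(j)})+r_0\log\frac{2eN\ell^{(j)}}{r_0}\le2m\log(2e\ell^{(j)})+\frac{r_0w}d .
\]
Here we used $\log(eN/m)\le w/d$, $r_0\le m$ and $r_0\log(m/r_0)\le m$. Summing over $j\in A$, we obtain $\log\cN_A\le m(\Delta-1)$ outside $\mathcal B_I$.

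\smallskip
On $\mathcal B_I$ we use $\log\cN_A\le mw$. Since $\sum_I\bbE D_I=1$, \eqref{eq:bad} gives
\[
\bbE[D\log\cN_A]\le m(\Delta-1)+2Nmw\,e^{-mw}.
\]
The proposition follows because $m\ge N\F_\delta^2/36$.
\end{proof}

\subsection*{Conclusion}
Let $N$ be large. If $A$ is tight, \eqref{eq:H} and Proposition~\ref{prop:locate} give $H_A(D)\le m((|A|+\gep)t+\Delta)$. If $A$ is not tight, we use $\log\cN_A\le mw\le mt/9$ in \eqref{eq:H}, and get
\[
H_A(D)\le m\big(|A|-\tfrac12+\gep+\tfrac19\big)t+\log(2N)\le m|A|t .
\]
Hence $J(D)\le m((1+\gep)t+\Delta)$. Applying \eqref{eq:Phi} with a tight set, we also have
\[
\Phi(D)\ge m\big(\log(1/\rho)+(R-\gep)t-\Delta\big).
\]
But $\Phi(D)\le RJ(D)$ and $R>0$, by Lemma~\ref{lem:R}. Therefore
\[
\log(1/\rho)\le(R+1)(\gep t+\Delta)\le(R+1)\big(10\sqrt\gep\,w+C_\gep\log w\big),
\]
where the last step uses \eqref{eq:t}. As $\delta\downarrow0$ we have $\rho\sim\delta$ and $w\sim2d\log(1/\F_\delta)$, so
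\[
\limsup_{\delta\downarrow0}\frac{\log(1/\delta)}{\log(1/\F_\delta)}\le20\,d\,(R+1)\sqrt\gep .
\]
The number $R$ does not depend on $\gep$. Letting $\gep\downarrow0$ proves case I of Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:paths}}
Take $\delta=N^{-\gep/2}$. For large $N$ we have $\F(h_c+\delta)<N^{-2}$. By Lemma~\ref{lem:rare} with $p=1/N$, we have $Y_N(h_c+\delta)\le C_0N^{2\kappa}$ with probability at least $1-1/N$. On this event, the paths with at least $N^\gep$ contacts have total weight at most $C_0N^{2\kappa}\exp(-N^{\gep/2})$ at $h_c$. On the other hand $Z_{N\one}(h_c)\ge K(N\one)e^{\beta\omega_{N\one}+h_c}$, which exceeds $N^{-\kappa-1}$ with probability tending to one.\qed

\section{Proof for case II: $h_c=\ha$}\label{sec:II}

In this section and the next one, weights are evaluated at $h=\ha$ unless another value is displayed. Thus $\bbE e^{\beta\omega_x+h}=1$.

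\subsection{Preliminaries}
Let $\theta=(d+a/2)/(d+a)\in(1/2,1)$. We use two consequences of H\"older's inequality. First, since $a\theta/(1-\theta)=2d+a$, for non-negative numbers $(m_v)_{v\in\mathbb Z^d}$ and $r\ge0$ we have
\begin{equation}\label{eq:holder1}
\sum_{|v|\ge r}m_v^\theta\le C(1+r)^{-a/2}\Big(\sum_v(1+|v|)^am_v\Big)^\theta .
\end{equation}
Second, if $X\ge0$ and $\bbE X\le1$, then for $s>0$
\begin{equation}\label{eq:holder2}
\bbE X^\theta\le s^\theta+\bbP(X>s)^{1-\theta}.
\end{equation}

Let $Z_y^{[n]}$ be the total weight of the paths from $0$ to $y$ with exactly $n$ contacts. Then $\bbE Z_y^{[n]}=\bP(\tau_n=y)$. Put $\Theta_n=\sum_y\bbE[(Z_y^{[n]})^\theta]$ and $N_n=\lceil n^{3/a}\rceil$, and let $b=(1+3d/a)/(1-\theta)$.

\begin{lemma}\label{lem:crit}
If $\Theta_n<1$ for some $n$, then $h_c>\ha$. Moreover there is $n_0$ such that $\Theta_n<1$ whenever $n\ge n_0$ and
\begin{equation}\label{eq:crit}
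\bbP\big(Z_y^{[n]}>n^{-b}\big)\le n^{-b}\qquad\text{for all }|y|\le N_n .
\end{equation}
\end{lemma}

\begin{proof}
By Jensen's inequality and \eqref{eq:holder1}, $\Theta_1<\infty$. Decomposing at the $n$-th contact, and using independence and the subadditivity of $s\mapsto s^\theta$, we get $\Theta_{n+n'}\le\Theta_n\Theta_{n'}$. So if one term is smaller than $1$, the sequence decays exponentially. For small $\eta>0$ we then have
\[
\sup_y\bbE[Z_y(\ha+\eta)^\theta]\le\sum_ne^{\theta\eta n}\Theta_n<\infty,
\]
and $\F(\ha+\eta)=0$ by Jensen's inequality.

Since $a\le1$, we have $\bE(1+|\tau_n|)^a\le Cn$. By \eqref{eq:holder1}, the points $|y|>N_n$ contribute at most $Cn^{-1/2}$ to $\Theta_n$. Under \eqref{eq:crit}, by \eqref{eq:holder2}, the other points contribute at most $2N_n^d\,n^{-b(1-\theta)}\le C/n$.
\end{proof}

\subsection{The transition has finite order}
Assume that $h_c=\ha$. For small $\delta$, let $n=\lceil\delta^{-2}\rceil$ and $p=n^{-b}$. Suppose that $\F(\ha+\delta)<p/N_n$. By Lemma~\ref{lem:rare}, with probability at least $1-p$ we have, for all $|y|\le N_n$,
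\[
Z_y^{[n]}\le e^{-\delta n}\,Y_{N_n}(\ha+\delta)\le e^{-\sqrt n}\,C_0(N_n/p)^\kappa\le n^{-b}.
\]
Then \eqref{eq:crit} holds, and $h_c>\ha$, a contradiction. Hence $\F(\ha+\delta)\ge n^{-b}/N_n$, which proves case II of Theorem~\ref{thm:main}.\qed

\subsection{The exponent when $\alpha\le1$}

\begin{proposition}\label{prop:exp}
In any dimension, if $K$ is given by \eqref{eq:regK} with $\alpha\le1$ and $h_c=\ha$, then $\nu=1/\alpha$.
\end{proposition}

\begin{proof}
We take $a=\alpha/2$. Recall that $\bP(|\tau_1|>s)$ and $\bP(\tau_1^{(1)}>s)$ are both $s^{-\alpha+o(1)}$.

\smallskip
\emph{Upper bound on $\F$.} Let $r>0$ solve $\bE\exp(-r\tau_1^{(1)})=e^{-\delta}$. Then $e^{\delta-rx^{(1)}}K(x)$ is a probability, so $\bbE Z_{N\one}(\ha+\delta)\le e^{rN}$ and $\F(\ha+\delta)\le r$. Moreover $\delta\ge(1-e^{-1})\bP(\tau_1^{(1)}\ge1/r)$. Hence $\F(\ha+\delta)\le\delta^{1/\alpha+o(1)}$.

\smallskip
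\emph{Coarse graining.} Let $L$ be a large integer, and let $Q_v=Lv+(0,L\one]$ for $v\ge0$. A jump is \emph{long} if all its coordinates exceed $3L$. The probability $\pi_L$ that $\tau_1$ is long is of order $\varphi(L)L^{-\alpha}$. A long jump from $Q_v$ to $Q_{v+z}$ has $z\ge3\cdot\one$ and norm at least $\frac23L|z|$. By Potter's bound, its $K$-weight is at most
\begin{equation}\label{eq:potter}
C\,\pi_L\,L^{-d}\,|z|^{-(d+a)} .
\end{equation}
Let $W_v$ be $\pi_LL^{-d}$ times the total weight of the chains without long jumps that start in $Q_0$ and end in $Q_v$. Let $G$ be the number of jumps of $\tau$ before the first long one, and let $U$ be independent of $\tau$ and uniform in $Q_0$. Then
\[
\bbE W_v=\bP(U+\tau_G\in Q_v).
\]
We have $\bE G\le1/\pi_L=L^{\alpha+o(1)}$. Among the first $G$ jumps, the sum of the norms that are at most $L$ has mean at most $L^{1+o(1)}$, because $\alpha\le1$. The sum of the $a$-th powers of the other norms has mean at most $L^{a+o(1)}$. So $\bE|\tau_G|^a\le L^{a+o(1)}$, and
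\begin{equation}\label{eq:Wmom}
\sum_v(1+|v|)^a\,\bbE W_v\le L^{o(1)} .
\end{equation}

We claim that there is $c_1>0$ such that, for all large $L$,
\begin{equation}\label{eq:Wlow}
\sum_v\bbE W_v^\theta\ge c_1 .
\end{equation}
At any $h$, let $Y$ be the total weight of all the chains that start in $Q_0$. Cut these chains at their long jumps, and record the cubes where each piece starts and ends. By \eqref{eq:potter}, $Y$ is bounded by a sum of products of translates of the $W_v(h)$, and in each product the factors are independent. As $\theta(d+a)>d$, we get
\[
\bbE Y^\theta\le C_L\sum_{n\ge1}\Big(C_1\sum_v\bbE W_v(h)^\theta\Big)^n,
\]
where $C_1$ does not depend on $L$ or $h$. Take $c_1=1/C_1$, and suppose that \eqref{eq:Wlow} fails for some large $L$. For this $L$ and small $\eta>0$ we have $\bE[e^{\eta G}(1+|\tau_G|)^a]<\infty$. So by \eqref{eq:holder1} and dominated convergence, $\sum_v\bbE W_v(h)^\theta<c_1$ also for some $h>\ha$. For this $h$ we have $\bbE Y^\theta<\infty$. Since $Z_{N\one}\le Y_N$ is bounded by a sum of at most $N^d$ translates of $Y$, we obtain $\F(h)=0$. This contradicts $h_c=\ha$, and proves \eqref{eq:Wlow}.

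\smallskip
\emph{Lower bound on $\F$.} Fix $\eta\in(0,\alpha/2)$. Write $W_v=W_v'+W_v''$, where $W_v''$ collects the chains with at least $L^{\alpha-\eta}$ points. By \eqref{eq:holder1} and \eqref{eq:Wmom}, the indices $|v|>L^\eta$ contribute $o(1)$ to \eqref{eq:Wlow}. Moreover $\sum_v\bbE W'_v\le\pi_LL^{\alpha-\eta}=L^{-\eta+o(1)}$, so that
\[
\sum_{|v|\le L^\eta}\bbE[(W_v')^\theta]\le L^{\eta(d(1-\theta)-\theta)+o(1)}=o(1),
\]
because $d(1-\theta)<1/2<\theta$. Hence $\bbE[(W''_v)^\theta]\ge cL^{-d\eta}$ for some $|v|\le L^\eta$. With $C_2=2d/(1-\theta)$, \eqref{eq:holder2} gives, for large $L$,
\[
\bbP\big(W_v''\ge L^{-C_2\eta}\big)\ge L^{-C_2\eta}.
\]
Now let $L=\lceil\delta^{-1/(\alpha-2\eta)}\rceil$ and $L'=\lceil2L^{1+\eta}\rceil$. The chains counted in $W''_v$ lie in $(0,L'\one]$, so
\[
Y_{L'}(\ha+\delta)\ge e^{\delta L^{\alpha-\eta}}W''_v\ge e^{L^\eta}W''_v .
\]
For small $\delta$, Lemma~\ref{lem:rare} applies with $p=L^{-C_2\eta}$, and gives $\F(\ha+\delta)\ge L^{-C_2\eta}/L'$. The upper limit in \eqref{eq:nu} is therefore at most $(1+(C_2+1)\eta)/(\alpha-2\eta)$. It remains to let $\eta\downarrow0$.
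\end{proof}

\section{Proof of the shift of the critical point in dimension two}\label{sec:shift}

We work under the hypotheses of Theorem~\ref{thm:gps}, and we show that (a) or (b) implies $h_c>\ha$. For $x=(i,j)$, we call $\xi^{\{1\}}_i$, $\xi^{\{2\}}_j$ and $\xi^{\{1,2\}}_x$ the row, column and site variables of $x$. Let $\zeta=e^{\beta\omega_\one-\lambda}-1$, which is centered and not a.s.\ zero.

Let $m$ be large and $n=m^2$. Define a law $\widehat\bbP$ for $(\tau,\xi)$ as follows. The renewal $\tau$ has law $\bP$. Given $\tau$, the environment has density $\prod_{i=1}^ne^{\beta\omega_{\tau_i}-\lambda}$ with respect to $\bbP$. Then $\bbE[Z_y^{[n]}\ind_{\mathcal A}]=\widehat\bbP(\tau_n=y,\ \mathcal A)$ for every event $\mathcal A$ of the environment.

\subsection{A test for the presence of a path}

\begin{lemma}\label{lem:test}
Under {\rm(a)} or {\rm(b)}, there are events $\mathcal A_m$, depending on the variables attached to $(0,m\one]$, such that $\bbP(\mathcal A_m)=O(m^{-k})$ for every $k$, and $\widehat\bbP(\mathcal A_m)\to1$.
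\end{lemma}

\begin{proof}
Suppose first that (b) holds, say for the rows. Choose a bounded centered function $\psi$ of the row variable with $\bbE[\psi\zeta]>0$, and choose $1/2<\gamma<\gamma'<\min(\alpha,1)$. Let $X=\sum_{i\le m}\psi(\xi^{\{1\}}_i)$ and $\mathcal A_m=\{X\ge m^\gamma\}$. Hoeffding's inequality bounds $\bbP(\mathcal A_m)$. By the Marcinkiewicz--Zygmund law of large numbers, with probability tending to one at least $m^{\gamma'}$ contacts lie in the first $m$ rows. Given such a $\tau$, the variable $X$ has mean at least $cm^{\gamma'}$ and variance at most $Cm$. So $\widehat\bbP(\mathcal A_m)\to1$.

\smallskip
Suppose now that (a) holds and (b) does not. The conditional means of $\zeta$ given the row variable, and given the column variable, then vanish. Let $\psi_0=\operatorname{sign}\zeta$, and
\[
\psi=\psi_0-\bbE[\psi_0\mid\xi^{\{1\}}_1]-\bbE[\psi_0\mid\xi^{\{2\}}_1]+\bbE\psi_0 .
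\]
This function is bounded, its two conditional means vanish, and $\bbE[\psi\zeta]=\bbE|\zeta|>0$. Let $\psi_x$ be the same function of the three variables of $x$. Choose $\max(1/\alpha,1/2)<\gamma<1$ and $(1+\gamma)/2<\gamma'<1$, and set
\[
\mathcal U=\{x\in(0,m\one]:|x^{(1)}-x^{(2)}|\le m^\gamma\},\qquad X=\sum_{x\in\mathcal U}\psi_x,\qquad\mathcal A_m=\{X\ge m^{\gamma'}\}.
\]

Let $X_i$ be the contribution of the row $i$ to $X$. Under $\bbP$, given the column variables, the $X_i$ are independent and centered. Given its row variable, each $X_i$ is a sum of at most $3m^\gamma$ independent, bounded and centered terms. The Marcinkiewicz--Zygmund and Minkowski inequalities give, for $k\ge2$,
\[
\|X\|_{k}^2\le C_k\sum_{i\le m}\|X_i\|_k^2\le C_k'\,m^{1+\gamma}.
\]
Hence $\bbP(\mathcal A_m)$ decays faster than any power of $m$.

We turn to $\widehat\bbP$. The increments of $\tau^{(1)}-\tau^{(2)}$ are symmetric and have a finite moment of order $1/\gamma\in(1,2)$. So $\tau_i^{(1)}-\tau_i^{(2)}=o(i^\gamma)$ a.s. Since $\tau_1$ has a finite mean, $\mathcal U$ contains at least $cm$ contacts with probability tending to one.

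Condition on such a $\tau$. The variables split into independent blocks: the triple of each of the first $n$ contacts is a block, and every other variable is a block by itself. Each row variable and each column variable is still uniform. The contacts in $\mathcal U$ give a contribution to $X$ with mean at least $c'm$ and variance at most $Cm$. If $x\in\mathcal U$ is not a contact, its row and column variables lie in two different blocks. For two such sites $x\ne x'$, the product $\psi_x\psi_{x'}$ has mean zero unless these two unordered pairs of blocks coincide. Indeed, otherwise one can integrate the site variable of $x$ together with a block of $x$ that $x'$ does not use. For each $x$, the pairs coincide for at most one $x'\neq x$. So the other sites give a contribution with second moment at most $Cm^{1+\gamma}=o(m^2)$. Thus $\widehat\bbP(\mathcal A_m)\to1$.
\end{proof}

\subsection*{Conclusion}
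Let $\mathcal G$ be the event that $T_x\xi\in\mathcal A_m$ for some $x\ge0$ with $|x|\le N_n$. By Lemma~\ref{lem:test}, $\bbP(\mathcal G)$ decays faster than any power of $n$.

Under $\widehat\bbP$, consider the $m$ events $\{T_{\tau_{im}}\xi\in\mathcal A_m\}$, $0\le i<m$. Since $\tau_{(i+1)m}\ge\tau_{im}+m\one$, the $i$-th event only involves variables attached to $(\tau_{im},\tau_{(i+1)m}]$. So these events are independent, and each has probability $\widehat\bbP(\mathcal A_m)\ge1/2$. For $|y|\le N_n$ we deduce that $\bbE[Z_y^{[n]}\ind_{\mathcal G^c}]\le2^{-m}$, and therefore
\[
\bbP\big(Z_y^{[n]}>n^{-b}\big)\le\bbP(\mathcal G)+n^b2^{-m}\le n^{-b}
\]
for large $m$. By Lemma~\ref{lem:crit}, $h_c>\ha$.

We can now prove Theorem~\ref{thm:gps}. If $h_c>\ha$, then $\nu=+\infty$ by Theorem~\ref{thm:main}, and we have just seen that this is the case under (a) or (b). If $h_c=\ha$, then (a) fails, so $\alpha\le1$, and $\nu=1/\alpha$ by Proposition~\ref{prop:exp}.\qed

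\end{document}
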